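# Shokurov's index conjecture for klt threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cartier index of a klt threefold singularity is bounded in terms of its minimal log discrepancy. We also prove that the minimal log discrepancies of klt threefolds satisfy the ascending chain condition. Both results allow boundaries with standard coefficients.

## 1. Introduction

We work over $\mathbb C$. Shokurov's index conjecture [Kwk15, Question 5.2] predicts that the Cartier index of $K_X$ at a closed point $x$ is bounded in terms of $\dim X$ and $\operatorname{mld}_x(X)$.

It is known for surfaces [CH21], toric singularities [Amb09] and quotient singularities [NS22]. In dimension three it is known for terminal singularities [Kaw92], canonical singularities [Kwk15], terminal pairs [HLL22], and mld $0$ [Ish00, Fuj01].

Nakamura and Shibata [NS26] recently disproved the conjecture, using non-klt threefolds with mld $1$. They proposed restricting it to klt singularities or to mld $0$. We prove the klt form in dimension three. *Standard coefficients* are those of the form $1-1/n$.

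**Theorem A.** *For every $a>0$ there is an integer $r(a)$ with the following property. Let $(X,B)$ be a klt threefold pair with standard coefficients, and let $x$ be a closed point with $\operatorname{mld}_x(X,B)=a$. Then the Cartier index of $K_X+B$ at $x$ is at most $r(a)$.*

The first half of the proof also gives the following.

**Theorem B.** *The numbers $\operatorname{mld}_x(X,B)$, for klt threefold pairs with standard coefficients and closed points $x$, satisfy the ascending chain condition (ACC). Their accumulation points are rational. In particular, the global mlds of all $\mathbb Q$-Gorenstein threefolds satisfy the ACC.*

Following [Jia21, LX21], Liu and Luo [LL22] proved the last statement in the range $[5/6,\infty)$. The ACC was also known for terminal threefold pairs [HLL22], for pairs with boundedly many exceptional divisors of log discrepancy at most $1$ [HL22], on a fixed threefold [Kwk], and in bounded families [CL26]. These last four results allow DCC coefficients, which we do not treat. Our bound $r(a)$ is not effective.

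**Method.** Building on Reid and Jiang, Liu and Luo treat the character of the equation of a hyperquotient singularity as one more toric weight, counted with a minus sign. They then study the limits of these weights as the order of the group tends to infinity. We use this idea, with the limit expressed through closed subgroups of a torus as in [Law91, Bor97, Amb06].

Two further ingredients replace their case-by-case classification of weights.

* The mld of a cyclic quotient of a cDV point is computed by twisted jets of an absolutely bounded level (§3). So the limit argument sees all valuations, not only the monomial ones (§4).
* A large cyclic group behaves like a one-parameter subgroup. If the centre of a minimizing valuation has a "source" for this subgroup, we can lower the log discrepancy (§5). We find such a source in §§6–7.

## 2. Set-up

A function or form $h$ has *character* $\lambda\colon G\to\mathbb R/\mathbb Z$ if $g^*h=e^{2\pi i\lambda(g)}h$. We call $\lambda(g)$ the *angle* of $g$ on $h$.

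A *germ* $(V,o,G)$ is a canonical Gorenstein threefold point $o\in V$ with an action of a finite cyclic group $G$ fixing $o$. We require that the character $\kappa$ of a semi-invariant generator $\omega$ of $\omega_V$ be injective.

A *crepant model* is a projective crepant birational morphism $W\to V$ with $W$ normal. If it is equivariant and a subgroup $H\subset G$ fixes $y\in W$, then $(W,y,H)$ is again a germ. The equivariant MMP gives a terminal crepant model on which invariant divisors are $\mathbb Q$-Cartier. Its singularities are isolated cDV points [KM98, §5.3]. We count smooth points as cDV.

Let $v=c\operatorname{ord}_E$ with $c\in\mathbb Q_{>0}$, and let $A(v)=c\,a(E,V)$ be its log discrepancy. We call $v$ a *$g$-valuation* if $g$ fixes $E$ pointwise and has angle $c$ on its conormal line. In that case
$$A(v)\equiv\kappa(g)\pmod{\mathbb Z}.$$
We call $v$ *integral* if it is a $g$-valuation for some $g\in G$. Equivalently, $v$ is integer-valued on $\mathbb C(V)^G$.

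Let $a(g)$ be the least log discrepancy of a $g$-valuation centred at $o$, and put $\operatorname{mld}(V,o,G)=\min_g a(g)$. This is the mld of the quotient pair $(V/G,B)$, which is klt with standard coefficients. Conversely, the index one cover of a pair as in Theorem A is a germ, and $|G|$ is the index of $K_X+B$ [Kol13, §2.3].

We use three standard facts.

**(F1)** Suppose $G$ fixes pointwise a subvariety $Z$ of an equivariant crepant model $W$. Let $b$ be the least log discrepancy of an integral valuation with centre $Z$. Then $\operatorname{mld}(W,y,G)=b+\dim Z$ for general $y\in Z$ [Amb99, Proposition 2.1].

**(F2)** A klt point $x\in(X,B)$ has a *plt blow-up* $Y\to X$ [Xu14]. Its fibre over $x$ is a prime divisor $S$ with $-S$ ample, and $(Y,S+B_Y)$ is plt. The divisor $S$ is rational if $\dim X\le3$. If a finite group acts, a plt blow-up of the quotient pulls back to an equivariant one: the preimage of $S$ is connected and is a plt boundary, hence irreducible.

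**(F3)** Let $u_1,\dots,u_c$ be $g$-eigencoordinates at the generic point of the centre of a $g$-valuation $v$ on a smooth model. Suppose $\operatorname{div}\omega=\sum(A_j-1)\operatorname{div}u_j$ there. Then $v(u_j)$ is congruent to the angle of $g$ on $u_j$, and $A(v)\ge\sum A_jv(u_j)$. Equality holds exactly when $v$ is monomial. Conversely, positive weights congruent to the angles define a monomial $g$-valuation.

## 3. A jet formula at bounded level

Let $(V,o,G)$ be a cDV germ. Write it analytically as $\{f=0\}\subset\mathbb C^4$, with $f$ semi-invariant and with coordinates $x_j$ of characters $\lambda_j$. Put
$$\Lambda=\{w\in\mathbb R^4: w\equiv(\lambda_1(g),\dots,\lambda_4(g))\bmod\mathbb Z^4\text{ for some }g\in G\}.$$
We say that $w$ *represents* $g$. Choose a monomial $x^\chi$ of $f$ of degree at most two, and set
$$|w|=\sum w_j,\qquad \kappa(w)=|w|-\langle\chi,w\rangle .$$
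Since $\omega$ is a unit times $\operatorname{Res}(dx/f)$, we have $\kappa(w)\equiv\kappa(g)$.

Let $\mathcal O=\mathbb C[[t]]$ and write $t^wy=(t^{w_j}y_j)_j$. For $w\in\Lambda$ with positive entries and $m\in\langle\chi,w\rangle+\mathbb Z$, define
$$J_f(w,m)=\{y\in\mathcal O^4:\operatorname{ord}_tf(t^wy)\ge m\},\qquad
\delta_f(w,m)=|w|-m+\operatorname{codim}J_f(w,m).$$

The cylinder $J_f(w,m)$ depends only on the terms of $f$ of $w$-weight less than $m$. It is a cone if the coefficient of $t^l$ in $y_j$ is given the positive degree $w_j+l$. Hence:

**(3.1)** For fixed $(w,m)$, the number $\delta_f(w,m)$ is lower semicontinuous in $f$. It is unchanged by rescaling $f$ or the variables.

Without the uniform bound on $m$, the next proposition follows the arc-space arguments of [EMY03, NS23].

**Proposition 3.2.** *If $w$ represents $g$, then $\delta_f(w,m)\ge a(g)$. Equality holds if $w\in(0,1]^4$ and $m\ge M:=300$. Moreover, $a(g)\le4$.*

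*Proof.* The cylinder $J_f(w+e_j,m)$ is identified with $J_f(w,m)\cap\{y_j(0)=0\}$. Thus $\delta_f(w+e_j,m)\ge\delta_f(w,m)$, and we may assume $w\in(0,1]^4$. Let $\mu\in(0,2]$ be the $w$-order of $f$. Put $\tilde f=t^{-\mu}f(t^wy)\in\mathbb C[y][[t]]$ and $J(m)=J_f(w,m)$.

*Step 1: change of variables.* Let $r=|G|$. A *twisted arc* is an arc $\operatorname{Spec}\mathbb C[[t^{1/r}]]\to V$ centred at $o$ that intertwines $t^{1/r}\mapsto e^{2\pi i/r}t^{1/r}$ with $g$. These are exactly the arcs $x=t^wy$ with $\tilde f(y)=0$.

Define the *weight* of a set of twisted arcs as minus the dimension of its motivic volume with respect to $\omega$. On a smooth $\mathcal O$-model, the weight of a cylinder on which $\omega$ has constant order is that order plus its codimension. By the change of variables formula over $\mathcal O$ [DL02, CNS18], weights can be computed on $V$ or on an equivariant resolution.

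On $V$, the form $\omega$ is a unit times $t^{|w|-\mu}\operatorname{Res}(dy/\tilde f)$. Let $J^e(m)\subset J(m)$ be the locus where the Jacobian ideal of $\tilde f$ has order $e$. By Hensel's lemma, the twisted arcs with Jacobian order $e$ have weight
$$\delta^e=|w|-m+\operatorname{codim}J^e(m)\qquad(m\gg0).$$

Now take an equivariant log resolution $U$ of $V$ and $\mathfrak m_o$ on which distinct conjugate exceptional divisors are disjoint. Stratify the twisted arcs on $U$ by their centres and by the orders $n_j$ of normal eigencoordinates as in (F3). A stratum has weight $\sum A_jn_j$, which is the log discrepancy of the corresponding monomial $g$-valuation. By (F3),
$$a(g)=\min_e\delta^e .$$

By (F2), we may assume that $U$ contains a smooth invariant rational surface over $o$. The holomorphic Lefschetz formula gives a fixed point of $g$ on this surface. So there are twisted arcs, not contained in $\operatorname{Sing}V$, for which $y$ has arbitrarily large order.

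*Step 2: the inequality.* Let $C$ be a component of $J(m)$ of least codimension. It is a cone and a cylinder, so it contains every $y$ of sufficiently large order. In particular, it contains a twisted arc with finite Jacobian order $e$.

For $m'\gg0$, the set $C\cap J(m')$ is cut out in $C$ by $m'-m$ equations. A component through our arc has codimension at most $\operatorname{codim}C+m'-m$, and generic Jacobian order $e'\le e$. Hence $a(g)\le\delta^{e'}\le\delta_f(w,m)$. Taking $m=\mu$ gives $a(g)\le4$.

*Step 3: a uniform bound on derivatives.* Let $I\subset\mathcal O_V$ be generated by the first derivatives of $f$ and the $2\times2$ minors of its Hessian. This construction does not depend on the coordinates or the equation.

For a Du Val surface $S$, the ADE equations show that the corresponding ideal contains $\mathfrak m_S^3$. Also $\operatorname{lct}(S;\mathfrak m_S)\ge1/6$, because the fundamental cycle has coefficients at most $6$. Inversion of adjunction from a general hyperplane section now gives $\operatorname{lct}(V;I)\ge1/18$.

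So a valuation computing $a(g)$ has order at most $72$ on $I$. Let $J^\circ(m)\subset J(m)$ be the open set where some first derivative or $2\times2$ Hessian minor of $\tilde f$ has order at most $76$. It contains the general arcs of a stratum of least weight. By Step 1,
$$|w|-m'+\operatorname{codim}J^\circ(m')\le a(g)\qquad(m'\gg0).\tag{3.3}$$

*Step 4: stabilization.* Let $m\ge M$. We claim that no component of $J^\circ(m)$ lies in $J(m+1)$. This gives $\operatorname{codim}J^\circ(m+1)\ge\operatorname{codim}J^\circ(m)+1$, and then (3.3) yields $\delta_f(w,m)\le a(g)$.

It suffices to find, through each $y\in J^\circ(m+1)$, a line contained in $J(m)$ but not in $J(m+1)$. Put $n=m-\mu\ge298$. After an $\mathcal O$-linear change of the variables $z$,
$$\tilde f(y+z)=\tilde f(y)+\sum l_jz_j+\sum t^{d_j}z_j^2+(\text{terms of degree}\ge3),$$
where $d_1\le\dots\le d_4\le\infty$. Let $b_j=\operatorname{ord}l_j$.

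If some $b_j\le76$, take $z=t^{n-b_j}e_j$. Otherwise $d_1,d_2\le76$, and we use the first applicable choice below.

* If $2b_j\le n+d_j$ for some $j\le2$, take $z=t^{n-b_j}e_j$.
* If $n-d_j$ is even for some $j\le2$, take $z=t^{(n-d_j)/2}e_j$.
* Otherwise take $z=(1+t)t^{(n-d_1-1)/2}e_1+\sqrt{-1}\,t^{(n-d_2-1)/2}e_2$.

In every case $\operatorname{ord}z\ge(n-77)/2$, so the terms of degree at least three have order greater than $n$. The linear and quadratic parts have order at least $n$, and one of them has order exactly $n$. Thus, for $s\in\mathbb C$,
$$\tilde f(y+sz)\equiv(c_1s+c_2s^2)t^n\pmod{t^{n+1}},\qquad(c_1,c_2)\ne(0,0).$$
This gives the required line. ∎

## 4. Limits of weights

We now consider sequences indexed by $i\in\mathbb N$, often omitting the index. Fix a nonprincipal ultrafilter. Limits are taken along it, and assertions are meant for all $i$ in some member of it. *Bounded* means bounded independently of $i$ in this sense. Data with finitely many possible values are treated as constant.

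For a sequence of germs, let $\mathcal X$ be the ultraproduct of the character groups of the $G_i$. Let $h=(h_i)$ be a semi-invariant power series of character $\lambda\in\mathcal X$, in variables of characters $\theta_j\in\mathcal X$. Its *homogeneous part* $h^0$ is the sum of the terms whose exponent $\beta$ satisfies $\sum\beta_j\theta_j=\lambda$ in $\mathcal X$. Any other fixed monomial has coefficient zero for almost all $i$. Therefore
$$\operatorname{ord}(h-h^0)\to\infty .$$

For a sequence of cDV germs, put
$$R=\Big\{\beta\in\mathbb Z^4:\sum\beta_j\lambda_j=0\text{ in }\mathcal X\Big\},\qquad
\Lambda_\infty=\{w:\langle R,w\rangle\subset\mathbb Z\},\qquad L=R^\perp\subset\mathbb R^4.$$
The next lemma is a form of Lawrence's compactness principle [Law91].

**Lemma 4.1.** *We have $\Lambda_i\subset\Lambda_\infty$, and $\Lambda_\infty$ is the set of limits of sequences $w_i\in\Lambda_i$. If $w_i\to w$, then $w_i-w\in L$.*

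*Proof.* The inclusion holds because $R$ is finitely generated. The last assertion holds because $L$ is open in $\Lambda_\infty$.

The limits form a closed subgroup of $\Lambda_\infty$ containing $\mathbb Z^4$. If $\beta\notin R$, then $\langle\beta,\Lambda_i\rangle$ is nontrivial modulo $\mathbb Z$. So some $w_i\in\Lambda_i\cap[0,1]^4$ has $\langle\beta,w_i\rangle\in[1/3,2/3]+\mathbb Z$. The annihilator of the group of limits is therefore exactly $R$, and duality finishes the proof. ∎

For $\zeta\in L$ we have
$$f^0(t^{w+\zeta}y)=t^{\langle\chi,\zeta\rangle}f^0(t^wy).\tag{4.2}$$
If $w_i'\in\Lambda_i$ converges to a vector with positive entries and $m_i'$ is bounded, then $f-f^0$ has no terms of $w_i'$-weight below $m_i'$. In that case
$$\delta_f(w_i',m_i')=\delta_{f^0}(w_i',m_i').\tag{4.3}$$

**Theorem 4.4.** *Let $(V_i,o_i,G_i)$ be cDV germs with $|G_i|\to\infty$, whose mlds $a_i$ converge to $a$. Then $a_i>a$, and $a$ is rational.*

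*Proof.* By Proposition 3.2, $a_i=\delta_f(w_i,m_i)$ for some $w_i\in\Lambda_i\cap(0,1]^4$ and $m_i\in[M,M+1)$. Put $w=\lim w_i$ and
$$P=\{j:w_j=0\},\qquad \mathcal C=\{\xi\in L:\xi_j>0\text{ for all }j\in P\}.$$
The cone $\mathcal C$ is open in $L$ and contains $w_i-w$. Fix an integral vector $\xi^0\in\mathcal C$.

Consider a monomial $x^\beta$ of $f-f^0$ of $w_i$-weight less than $m_i$. Its degree in the variables outside $P$ is bounded, while $\operatorname{ord}(f-f^0)\to\infty$. Hence all these monomials satisfy $\langle\beta-\chi,\xi^0\rangle>0$. Modulo terms of weight at least $m_i$, it follows that $\sigma^{-\langle\chi,\xi^0\rangle}f(\sigma^{\xi^0}x)\to f^0$ as $\sigma\to0$. By (3.1),
$$\delta_{f^0}(w_i,m_i)\le a_i .$$

Let $\xi\in\mathcal C$ be small enough that $w+\xi$ has positive entries. Choose $w_i'\in\Lambda_i$ converging to $w+\xi$. Put $\zeta_i=w_i'-w_i\in L$ and $m_i'=m_i+\langle\chi,\zeta_i\rangle$. By Proposition 3.2, (4.3) and (4.2),
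$$a_i\le\delta_f(w_i',m_i')=\delta_{f^0}(w_i,m_i)+\kappa(\zeta_i)\le a_i+\kappa(\zeta_i).$$
Since $\zeta_i\to\xi$, we conclude that $\kappa\ge0$ on $\mathcal C$.

The linear form $\kappa$ does not vanish on $L$. Otherwise a fixed multiple of it would lie in $R$, and $|G_i|$ would be bounded. So $\kappa>0$ on the open cone $\mathcal C$. The number $a_i-\kappa(w_i)$ is a bounded integer, hence constant. Therefore
$$a_i-a=\kappa(w_i-w)>0 .$$

Finally, $w$ minimizes $\kappa$ on the rational polyhedron $(w_i+L)\cap\mathbb R^4_{\ge0}$. Thus $\kappa(w)$ is rational, and so is $a$. ∎

*Proof of Theorem B.* The mld of a cDV germ lies in $\frac1{|G|}\mathbb Z\cap(0,4]$. So along any sequence of distinct such values we have $|G|\to\infty$. By Theorem 4.4, these values satisfy the ACC and have rational accumulation points.

Now let $(V,o,G)$ be any germ, with mld $a$ computed by a $g$-valuation. Let $Z$ be its centre on an equivariant terminal crepant model $W$. By (F1), for general $y\in Z$ the cDV germ $(W,y,\langle g\rangle)$ has mld $a+\dim Z$. Since $\dim Z\le2$, the local statements follow.

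A positive global mld is computed over a closed point or over a curve. In the second case it equals the mld at a general point of the curve, minus $1$. This gives the last statement. ∎

## 5. Moving a minimizing valuation

Suppose Theorem A fails for some $a$. Then there is a sequence of germs with
$$|G|\to\infty,\qquad\operatorname{mld}(V,o,G)=a .$$
Let $v$ be a $\gamma$-valuation computing this mld. Since $\kappa(\gamma)\equiv a$, the order $q$ of $\gamma$ is the denominator of $a$.

To *shrink* $G$ means to replace it by a subgroup of bounded index containing $\gamma$. This preserves all our assumptions.

Passing to subgroups of bounded index does not change $\mathcal X\otimes\mathbb Q$. This vector space has dimension at most the continuum, and $\kappa$ is nonzero in it. Fix an injective $\mathbb Q$-linear map
$$\eta\colon\mathcal X\otimes\mathbb Q\to\mathbb R\qquad\text{with}\qquad\eta(\kappa)<0.$$

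Let $G$ act on a smooth projective variety $Y$. A *source* of $Y$ is a point fixed by a subgroup of bounded index, at which the characters $\theta$ of local eigencoordinates all satisfy $\eta(\theta)\ge0$. A source of a singular curve means a source of its normalization.

**Lemma 5.1.**

1. *Projective spaces have sources. So do varieties on which $G$ acts through a bounded group.*
2. *For an equivariant finite map of curves of bounded degree, one curve has a source if and only if the other does.*
3. *An equivariant $\mathbb P^1$-bundle over a curve with a source has a source.*
4. *Smooth rational surfaces of bounded Picard number have sources.*

*Proof.* For (1), diagonalize the action and choose $j$ minimizing the value of $\eta$ on the character of $X_j/X_0$. The $j$-th coordinate point is a source. The second assertion is clear.

For (2), the fibres have bounded size, and the local characters differ by the bounded ramification index. For (3), take a source in the fibre over a source.

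For (4), finite subgroups of $\mathrm{GL}_\rho(\mathbb Z)$ have order bounded in terms of $\rho$. So a subgroup of bounded index acts trivially on the Picard group. We can then contract equivariantly, in boundedly many steps, to $\mathbb P^2$ or a $\mathbb P^1$-bundle over $\mathbb P^1$. Sources lift through each blow-up: if $\eta(\theta_2)\ge\eta(\theta_1)\ge0$, use the point with characters $\theta_1$ and $\theta_2-\theta_1$. ∎

**Proposition 5.2.** *Assume that $G$ preserves $v$. Let $W$ be an equivariant crepant model with cDV singularities, let $Z\subset W$ be the centre of $v$, and put $k=\dim Z$. Let $\nu\colon\bar Z\to Z$ be an equivariant resolution. Then the following cannot both hold:*

* *(a) $\bar Z$ has a source;*
* *(b) the Jacobian ideal, defined by the image of $\nu^*\Omega_W^k\to\Omega^k_{\bar Z}$, has bounded order at all points of $\bar Z$.*

*Proof.* Assume both hold. The element $\gamma$ acts trivially on $\bar Z$, and characters killed by $\eta$ have bounded order. After shrinking, $G$ therefore fixes the source, and each local character $\theta$ there is trivial or satisfies $\eta(\theta)>0$. Call the coordinates of the second kind *positive*.

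Let $\Phi$ be the component of $\bar Z^G$ through the source, and put $k_0=\dim\nu(\Phi)$. Choose a general point $\bar p\in\Phi$ and let $p_0=\nu(\bar p)$. Since $Z$ lies over $o$, (F1) gives
$$\operatorname{mld}(W,p_0,G)\ge a+k_0.\tag{5.3}$$
We will contradict this. Present the germ $(W,p_0,G)$ as $\{f=0\}\subset\mathbb C^4$, with the notation of §§3–4.

*Step 1: a parametrization.* Put $l=k-k_0$. There is an equivariant analytic germ $c\colon(\mathbb C^l,0)\to(Z,p_0)$ with these properties:

* each coordinate of $\mathbb C^l$ is invariant or positive;
* the components $c_j$ lie in the ideal of the positive coordinates;
* some $l\times l$ Jacobian minor of $c$ has bounded order.

If $l=0$, take the constant map. If $k_0=0$, take the germ of $\nu$ at $\bar p$.

In the remaining case $k=2$ and $k_0=1$. Choose eigencoordinates with $\Phi=\{s_1=0\}$. Near the general point $\bar p$ the Jacobian ideal is $(s_1^b)$ with $b$ bounded. It is contained in the ideal generated by the $\partial\nu_j/\partial s_1$. So we can take $c(s_1)=\nu(s_1,0)$.

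The order of $c-c^0$ in the positive coordinates tends to infinity. In particular, $c^0$ has generic rank $l$. Put
$$P=\{j:c_j^0\ne0\},\qquad\xi=(\eta(\lambda_1),\dots,\eta(\lambda_4))\in L.$$
Then $\xi_j>0$ for $j\in P$, and $\kappa(\xi)=\eta(\kappa)<0$.

*Step 2: passage to homogeneous parts.* Let $w\in(0,1]^4$ represent $\gamma$. Its entries lie in $\frac1q\mathbb Z$, so $w$ is constant. We have $w_j=1$ for $j\in P$, because $\gamma$ fixes $Z$ pointwise. Fix $m\in[M,M+1)$ congruent to $\langle\chi,w\rangle$.

At a general point $p\in Z$, (F1) gives $\operatorname{mld}(W,p,\langle\gamma\rangle)=a+k$. Since $\kappa$ is injective, this value is attained by a $\gamma$-valuation. Proposition 3.2 and (3.1) give
$$\delta_{f(p+\,\cdot\,)}(w,m)\le a+k\qquad\text{for all }p\in Z\text{ near }p_0.$$
This condition involves only the derivatives $\partial^\beta f(p)$ with $|\beta|\le qm$.

Put $h_\beta=(\partial^\beta f)\circ c$ for these finitely many $\beta$. The order of $h_\beta-(\partial^\beta f^0)\circ c^0$ in the positive coordinates tends to infinity, and $(\partial^\beta f^0)\circ c^0$ is homogeneous. For real $\sigma>0$, let $\sigma\cdot s$ multiply a coordinate of character $\theta$ by $\sigma^{\eta(\theta)}$. Then
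$$\sigma^{\langle\beta-\chi,\xi\rangle}h_\beta(\sigma\cdot s)\longrightarrow(\partial^\beta f^0)(c^0(s))\qquad(\sigma\to0).$$
The factors $\sigma^{\langle\beta-\chi,\xi\rangle}$ amount to rescaling the equation and the variables. By (3.1),
$$\delta_{f^0(p+\,\cdot\,)}(w,m)\le a+k\qquad\text{for all }p\in\operatorname{im}c^0.\tag{5.4}$$

*Step 3: translation.* Let $w^*=w-\sum_{j\in P}e_j$. Fix $\epsilon>0$ so that $w^*+\epsilon\xi$ has positive entries. By Lemma 4.1, choose $w'\in\Lambda$ converging to this vector. Put $\zeta=w'-w^*\in L$ and $m'=m+\langle\chi,\zeta\rangle$.

Map $J_{f^0}(w',m')$ to $\mathbb C^P$ by $y\mapsto(y_j(0))_{j\in P}$. Over a point $p\in\operatorname{im}c^0$, write $t^{w^*}y=p+t^wy'$. By (4.2), this identifies the fibre over $p$ with $J_{f^0(p+\,\cdot\,)}(w,m)$.

The Zariski closure of $\operatorname{im}c^0$ has dimension at least $l$. So (5.4) gives
$$\operatorname{codim}J_{f^0}(w',m')\le(|P|-l)+(a+k-|w|+m).$$
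Together with (4.3), this yields
$$\delta_f(w',m')\le a+k_0+\kappa(\zeta).$$
But $\kappa(\zeta)\to\epsilon\kappa(\xi)<0$. By Proposition 3.2, this contradicts (5.3). ∎

## 6. Bounded orbits

To apply Proposition 5.2 we need a subgroup of bounded index that preserves $v$. The bounds in this section are related to the Stein degree bounds of Birkar and Qu [BQ25]. We give direct proofs. Fix $\tau\in(0,1)$.

**Lemma 6.1.** *Let a finite group act on a plt pair $(Y,S+\Delta)$, with $S$ prime and $\mathbb Q$-Cartier. Let $E_1,\dots,E_N$ be an orbit of exceptional divisors with centres in $S$ and log discrepancy at most $1-\tau$. Then there is an equivariant extraction $Y'\to Y$ of the $E_j$ with the following property. On the strict transform $S'$, the different of the crepant boundary has an orbit of at least $\tau N$ components of coefficient at least $\tau$.*

*Proof.* Extract the $E_j$ by [BCHM10, Corollary 1.4.3], and take the relative ample model of $-\sum E_j$. It is unique, hence equivariant. At least one $E_j$ survives on it, so all do.

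The divisor $S'$ is the pullback of $S$ minus a positive multiple of $\sum E_j$. It is therefore $\mathbb Q$-Cartier and relatively ample, and it meets each $E_j$ in a divisor of $S'$.

Suppose a prime divisor $\Gamma\subset S'$ lies on exactly $n\ge1$ of the $E_j$. By plt adjunction, its coefficient in the different has the form $1-\frac1e+\frac de<1$, where $e\ge1$ and $d\ge n\tau$. So this coefficient is at least $\tau$, and $n\le1/\tau$. Every $E_j$ contains a conjugate of $\Gamma$, so $\Gamma$ has at least $\tau N$ conjugates. ∎

**Lemma 6.2.** *Let a finite group act on a projective klt surface pair $(S,\Delta)$ with $-(K_S+\Delta)$ nef and big. Then the orbit of a component of coefficient at least $\tau$ has size bounded in terms of $\tau$.*

*Proof.* Enlarge $\Delta$ to an invariant klt boundary with $K_S+\Delta\sim_{\mathbb Q}0$. Take the minimal resolution and run the equivariant MMP. We obtain a crepant pair $(S_0,\Delta_0)$ with $\Delta_0\ge0$, where $S_0$ is a smooth del Pezzo surface or a smooth conic bundle over $\mathbb P^1$.

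At most $2/\tau^2$ members of the orbit are centred at a given point $p$. Indeed, apply Lemma 6.1 to a plt blow-up of $p$ that is equivariant for the stabilizer. The different on its exceptional curve has degree less than $2$.

Call a point or curve of $S_0$ *bad* if it is the centre of a divisor of log discrepancy at most $1-\tau$. It remains to bound the number of bad centres, and for this we forget the group.

On $\mathbb P^2$ there are at most $3/\tau$ bad curves. If there is a bad point, $\Delta_0$ has multiplicity greater than $1$ there, and we can blow it up keeping the boundary effective. Every other smooth del Pezzo surface is a conic bundle. So assume that $S_0\to\mathbb P^1$ is a conic bundle.

There are at most $2/\tau$ horizontal bad curves. A fibre containing a bad centre contributes at least $\tau$ to the discriminant in the canonical bundle formula. The moduli part is nef [Amb04], so there are at most $2/\tau$ such fibres.

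Each fibre has at most two components. For a component $C$, write $\Delta_0=bC+\Delta'$ with $C\not\subset\operatorname{Supp}\Delta'$. Then $\Delta'\cdot C\le2$. Let $p\in C$ and put $d=(\Delta'\cdot C)_p$. If $d=0$, then $p$ is not bad. If $0<d<\tau$, then $(S_0,C+\Delta'/d)$ is lc at $p$ by inversion of adjunction. Interpolating with $(S_0,C)$ gives $\operatorname{mld}_p(S_0,C+\Delta')\ge1-d$, so again $p$ is not bad. Thus $C$ contains at most $2/\tau$ bad points. ∎

**Proposition 6.3.** *There are absolute constants $n_0$ and $N_0$ such that every germ $(V,o,G)$ has the following properties.*

1. *There is a function $h$ vanishing at $o$ such that $(V,\frac1{n_0}\operatorname{div}h)$ is lc near $o$.*
2. *An integral valuation centred at $o$ with log discrepancy at most $1$ has at most $N_0$ conjugates.*

*Proof.* Let $(X,B)$ be the quotient pair, and let $(Y_0,S_0+B_0)$ be a plt blow-up of the image of $o$. We use boundedness of complements [Bir19, Theorem 1.8]. It gives an absolute constant $n_0$ and $B^+\ge B_0$ such that, near $S_0$, the pair $(Y_0,S_0+B^+)$ is lc and $n_0(K_{Y_0}+S_0+B^+)\sim0$.

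Push this complement to $X$ and pull it back to $V$. We get an effective lc boundary that is not klt at $o$ and whose $n_0$-th multiple is principal. This proves (1).

A valuation as in (2) lies over a divisor $E$ over $X$ with $a(E,X,B)\le1$. If $E=S_0$, the valuation is invariant by (F2). Otherwise
$$a(E,Y_0,S_0+B^+)\le a(E,Y_0,S_0+B_0)<1,$$
so the first number is at most $1-1/n_0$. Put $\Delta_0=(B_0+B^+)/2$ and $\tau=1/(2n_0)$. The pair $(Y_0,S_0+\Delta_0)$ is plt, its log canonical divisor is anti-ample over $X$, and $E$ has log discrepancy at most $1-\tau$.

Let $H\subset G$ be the inertia group of $E$. Let $(Y,S+\Delta)$ be the crepant pullback of this pair to the normalization of $Y_0$ in $\mathbb C(V)^H$. It is plt, $\Delta$ is effective since $\Delta_0\ge B_0$, and $S$ is irreducible.

The extension $\mathbb C(V)^H/\mathbb C(X)$ is unramified along $E$. So the divisors above $E$ still have log discrepancy at most $1-\tau$. They correspond bijectively to the conjugates of our valuation. Apply Lemma 6.1 to them. The surface $S'$ with its different is klt with nef and big anti-log-canonical divisor, so Lemma 6.2 gives (2). ∎

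## 7. Proof of Theorem A

We use two classification results.

**(R1)** [Rei80, Theorem 2.11], [KM98, Theorem 5.35]. If $o\in V$ is not cDV, there is a crepant model $V_1\to V$ that is an isomorphism outside $o$. It is the blow-up of $o$ or, for a double point, a weighted blow-up with weights $(2,1,1,1)$ or $(3,2,1,1)$. Its exceptional divisor $F$ is Cartier and anti-ample. For weights $(3,2,1,1)$ the divisor $F$ is integral; in the other cases $\mathcal O_F(-F)$ is globally generated.

This model can be taken equivariant, since the square and the cube in the equation can be completed equivariantly.

**(R2)** [HW81], [Rei94, Theorem 1.1 and §4]. Let $D$ be an integral Gorenstein projective surface with $-K_D$ ample, and put $d=K_D^2$. Then one of the following holds:

* $D$ is rational with Du Val singularities, and $d\le9$;
* $D$ is a cone over an elliptic curve polarized in degree $d$;
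* $D$ is non-normal, its normalization is $\mathbb P^2$, a smooth rational scroll or a cone over a rational normal curve, and the conductor on the normalization is a possibly degenerate conic.

The divisor $-3K_D$ is very ample. If $d\ge3$, then $-K_D$ embeds $D$ as a nondegenerate surface in $\mathbb P^d$.

We return to the sequence of §5.

### Step 1. Choice of the germ

If the germs are cDV, Theorem 4.4 gives a contradiction. Otherwise (R1) shows that $a\le1$. By Proposition 6.3, we may shrink $G$ so that it preserves $v$.

There are only finitely many crepant exceptional divisors over $V$. Among the equivariant crepant models on which the centre of $v$ is a point, choose one with the most exceptional divisors. Replace $(V,o)$ by this model and this point. The mld is still $a$.

By Theorem 4.4, the new germ is not cDV. By maximality, **the centre of $v$ on $V_1$ has positive dimension.**

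We need the following description of $F$.

**(7.1)** *Either $F$ is an elliptic cone and $G$ acts on its base through a bounded group, or every reduced component of $F$ is rational. In both cases, no reduced component is singular along an irrational curve.*

Suppose first that $F$ is integral, so that (R2) applies. If $F$ is an elliptic cone, a local equation of $F$ in $V_1$ deforms its vertex to surfaces with at most Du Val singularities. By openness of versality, the vertex is smoothable. A smoothable simple elliptic singularity has degree at most $9$ [Pin74]. Since $G$ preserves the polarization of the base, it acts on the base through a bounded group.

Suppose next that $F$ is not integral, and take a general $H\in|\mathcal O_F(-F)|$. Kawamata–Viehweg vanishing gives $h^0(\mathcal O_F)=1$ and $h^1(\mathcal O_F)=0$. Since $\omega_F\cong\mathcal O_F(F)$, duality and adjunction give $h^0(\mathcal O_H)=1$ and $\omega_H\cong\mathcal O_H$.

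For a reduced component $D$ of $F$, the integral curve $H_D=H\cap D$ is a proper subscheme of $H$. Hence
$$H^1(\mathcal O_{H_D})^*=\operatorname{Hom}(\mathcal O_{H_D},\mathcal O_H)=0.$$
So the ample Cartier divisor $H_D$ is a smooth rational curve. Therefore $D$ is rational with isolated singularities. This proves (7.1).

### Step 2. Centres that are curves

Suppose the centre of $v$ on an equivariant crepant model is a curve $C$.

First assume that the model is generically smooth along $C$. Let $\alpha_1,\alpha_2\in(0,1]$ be the conormal angles of $\gamma$. By (F3) and the minimality of $A(v)$, the valuation $v$ is monomial with weights $\alpha_1,\alpha_2$, and $a=\alpha_1+\alpha_2$. Since $a\le1$, both angles are less than $1$. Thus $\gamma\ne1$, and so $a\ne1$. We have shown:

**(7.2)** *If the model is generically smooth along $C$, then $C$ is a component of the fixed locus of $\gamma$, and $a=\alpha_1+\alpha_2<1$.*

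In general, the model has a transversal Du Val singularity along $C$. On its minimal resolution, $v$ is centred either on an exceptional divisor or on a curve as in (7.2). Monodromy permutes the transversal exceptional curves by Dynkin diagram automorphisms, so their orbits have size at most $3$. Each such curve contains at most two isolated fixed points of $\gamma$. Consequently:

**(7.3)** *The residue field of $v$ is ruled over a curve $C_v$ of degree at most $6$ over $C$.*

### Step 3. Every such curve $C$ has a source

The surface argument below is in the spirit of [BL21].

We may assume that $C$ is irrational. Then the ruling in (7.3) is unique. So $C_v$ does not depend on the model, and $G$ acts on it. By Lemma 5.1(2), it suffices to show that $C_v$ has a source.

If the centre of $v$ on $V_1$ is a surface, that surface is irrational. By (7.1), it is an elliptic cone with base $C_v$, and $C_v$ has a source.

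Otherwise the centre on $V_1$ is a curve $C_1$. By (7.3), it suffices to find a source of $C_1$, and we may assume that $C_1$ is irrational. Choose a reduced component $D$ of $F$ containing $C_1$. By (7.1), $D$ is generically smooth along $C_1$.

*Suppose $D=F$ is an elliptic cone.* Then $V_1$ is generically smooth along $C_1$. By (7.2), $\gamma$ acts nontrivially on $D$. It fixes $C_1$ pointwise, so it acts trivially on the base and nontrivially on a general line of the cone. Hence $C_1$ has degree at most two over the base, and it has a source.

*Suppose $D$ is rational.* By Proposition 6.3, a subgroup of bounded index preserves $D$. Let $b$ be the multiplicity of $D$ in $F$. Adjunction to the normalization $D'$ of $D$ gives
$$(K_{V_1}+F/b)|_{D'}=K_{D'}+\Theta,\qquad\Theta\ge0,$$
and this divisor is anti-ample [Kol13, §4.1].

If $V_1$ is singular along $C_1$, the coefficient of $C_1$ in $\Theta$ is at least $1/2$. The same holds if $\gamma D\ne D$, because $\gamma D$ contains $C_1$ and has coefficient $1$ in $F/b$. In the remaining case, (7.2) shows that $\gamma$ acts nontrivially on $D'$ and fixes $C_1$ pointwise. We then replace $(D',\Theta)$ by its quotient pair under $\gamma$, on which the birational image of $C_1$ has coefficient at least $1/2$.

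Take the minimal resolution of $D'$ and run the equivariant MMP. The irrational curve $C_1$ is not contracted. Its image $\Gamma$ lies on a smooth del Pezzo surface or an equivariant conic bundle over $\mathbb P^1$, and $-(K+\frac12\Gamma)$ is pseudo-effective.

On a conic bundle, $\Gamma$ has degree at most $4$ over $\mathbb P^1$, so it has a source.

On a del Pezzo surface, $1\le-K\cdot\Gamma\le18$. The Hodge index theorem bounds the genus of $\Gamma$. The group preserves a polarization of bounded degree on a curve of bounded positive genus, so it acts through a bounded group. Again $\Gamma$ has a source.

### Step 4. The contradiction

Let $W$ be an equivariant terminal crepant model as in §2, and consider the centre of $v$ on $W$. If it is a point, Theorem 4.4 gives a contradiction.

**The centre is a curve $C$.** Condition (a) of Proposition 5.2 holds by Step 3. For (b), it suffices to bound the multiplicity of $C$ at each point.

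Present $W$ near that point as $\{f=0\}\subset\mathbb C^4$ with $\gamma$ diagonal, and let $N$ be the fixed subspace of $\gamma$. By (7.2), the branches of $C$ are components of $N\cap\{f=0\}$. So either $\dim N=1$ and $C$ is smooth, or $\dim N=2$ and $f|_N\ne0$.

In the second case $f$ is $\gamma$-invariant, and the two coordinates normal to $N$ have angles $\alpha_1,\alpha_2$. Put $\rho=\operatorname{ord}(f|_N)$. For the weights $(1/\rho,1/\rho,\alpha_1,\alpha_2)$, every monomial of $f$ has weight at least $1$. The pair $(\mathbb C^4,\operatorname{div}f)$ is lc, so $2/\rho+a\ge1$. Thus
$$\operatorname{mult}C\le\rho\le\frac2{1-a}.$$
This contradicts Proposition 5.2.

**The centre is a divisor $D$.** Run an equivariant $(K_W+\epsilon D)$-MMP over $V$. By the negativity lemma, it contracts $D$ after finitely many flops. The flops preserve terminality. We may therefore assume that there is an equivariant contraction $W\to W'$ of $D$ with $-D$ relatively ample. There are two cases.

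*Case 1: $D$ maps to a curve $C$.* The only crepant exceptional divisor over $W'$ is $D$. So $W'$ is cDV by (R1), and it is singular along $C$. By Step 3, it again suffices to bound the multiplicity of $C$ at any sequence of points.

Write $W'=\{f=0\}\subset\mathbb C^4$ near such a point. The function $h$ of Proposition 6.3(1) vanishes on $C$; lift it to $\mathbb C^4$. Inversion of adjunction gives $\operatorname{lct}(f^{n_0}h)\ge1/n_0$.

Let $f_\infty$ and $h_\infty$ be the coefficientwise ultraproducts, regarded as power series over the ultrapower of $\mathbb C$. Log canonical thresholds commute with this limit [dFM09]. Hence $\operatorname{lct}(f_\infty^{n_0}h_\infty)\ge1/n_0$.

Put $\mathfrak a=(f,\partial_1f,\dots,\partial_4f,h)$, and define $\mathfrak a_\infty$ in the same way. Along a prime containing $\mathfrak a_\infty$, the series $f_\infty^{n_0}h_\infty$ has order at least $2n_0+1$. Such a prime has height at least three, since $2/(2n_0+1)<1/n_0$.

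Thus $\mathfrak m^b\subset\mathfrak a_\infty+(\ell)$ for some fixed $b$ and some complex linear form $\ell$. Modulo $\mathfrak m^{b+1}$, the same inclusion holds for $\mathfrak a$. Nakayama's lemma gives $\mathfrak m^b\subset\mathfrak a+(\ell)$. Since $\mathfrak a$ vanishes on $C$, we obtain $\operatorname{mult}C\le b^4$. This contradicts Proposition 5.2.

*Case 2: $D$ maps to a point.* A $\mathbb Q$-Cartier Weil divisor on a terminal Gorenstein threefold is Cartier [Kaw88, Lemma 5.1]. So $D$ is Gorenstein, $-K_D=-D|_D$ is ample, and (R2) applies. Let $\bar Z$ be the minimal resolution of the normalization of $D$.

Suppose $d=K_D^2\le9$. Then $D$ lies in a bounded family, and so, after stratifying the base, does the map $\bar Z\to D$. This gives condition (b) of Proposition 5.2. The surface $\bar Z$ is either rational of bounded Picard number, or a $\mathbb P^1$-bundle over an elliptic curve with an invariant polarization of bounded degree. Lemma 5.1 gives condition (a).

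Suppose $d\ge10$. The surface $D\subset\mathbb P^d$ cannot be a cone: its tangent space at the vertex would have dimension $d$, whereas $W$ has embedding dimension at most $4$. So the normalization of $D$ is a smooth rational scroll $\bar Z$, and it has a source.

Near any point of $\bar Z$, choose coordinates $s_1,s_2$ and a generator $\varphi$ of the conductor in the semilocal ring of the normalization. The conductor is a conic, so $\operatorname{ord}\varphi\le2$. The functions $\varphi$, $\varphi s_1$ and $\varphi s_2$ descend to $D$. The ideal of their $2\times2$ Jacobian minors contains $\varphi^2$. So the Jacobian ideal has order at most $4$, and (b) holds.

For all values of $d$, this contradicts Proposition 5.2.

Every case is impossible, so the sequence of §5 does not exist. This proves Theorem A. ∎

## References

* [Amb99] F. Ambro, *On minimal log discrepancies*, Math. Res. Lett. 6 (1999).
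* [Amb04] F. Ambro, *Shokurov's boundary property*, J. Differential Geom. 67 (2004).
* [Amb06] F. Ambro, *The set of toric minimal log discrepancies*, Cent. Eur. J. Math. 4 (2006).
* [Amb09] F. Ambro, *On the classification of toric singularities*, Contemp. Math. 502 (2009).
* [Bir19] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. 190 (2019).
* [BCHM10] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
* [BL21] C. Birkar, K. Loginov, *Bounding non-rationality of divisors on 3-fold Fano fibrations*, J. Reine Angew. Math. 779 (2021).
* [BQ25] C. Birkar, S. Qu, *Stein degree on log Calabi–Yau fibrations*, preprint (2025).
* [Bor97] A. Borisov, *Minimal discrepancies of toric singularities*, Manuscripta Math. 92 (1997).
* [CNS18] A. Chambert-Loir, J. Nicaise, J. Sebag, *Motivic Integration*, Birkhäuser (2018).
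* [CH21] G. Chen, J. Han, *Boundedness of $(\epsilon,n)$-complements for surfaces*, Adv. Math. 383 (2021).
* [CL26] W. Chen, K.-H. S. Lin, *On the ACC for minimal log discrepancies for bounded generalized sub-pairs*, arXiv:2609.20515.
* [dFM09] T. de Fernex, M. Mustață, *Limits of log canonical thresholds*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
* [DL02] J. Denef, F. Loeser, *Motivic integration, quotient singularities and the McKay correspondence*, Compositio Math. 131 (2002).
* [EMY03] L. Ein, M. Mustață, T. Yasuda, *Jet schemes, log discrepancies and inversion of adjunction*, Invent. Math. 153 (2003).
* [Fuj01] O. Fujino, *The indices of log canonical singularities*, Amer. J. Math. 123 (2001).
* [HL22] J. Han, J. Liu, *On termination of flips and exceptionally non-canonical singularities*, arXiv:2209.13122.
* [HLL22] J. Han, J. Liu, Y. Luo, *ACC for minimal log discrepancies of terminal threefolds*, arXiv:2202.05287.
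* [HW81] F. Hidaka, K. Watanabe, *Normal Gorenstein surfaces with ample anti-canonical divisor*, Tokyo J. Math. 4 (1981).
* [Ish00] S. Ishii, *The quotients of log-canonical singularities by finite groups*, Adv. Stud. Pure Math. 29 (2000).
* [Jia21] C. Jiang, *A gap theorem for minimal log discrepancies of non-canonical singularities in dimension three*, J. Algebraic Geom. 30 (2021).
* [Kwk15] M. Kawakita, *The index of a threefold canonical singularity*, Amer. J. Math. 137 (2015).
* [Kwk] M. Kawakita, *Minimal log discrepancies on a fixed threefold*, arXiv preprint.
* [Kaw88] Y. Kawamata, *Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces*, Ann. of Math. 127 (1988).
* [Kaw92] Y. Kawamata, appendix to V. V. Shokurov, *Threefold log flips*, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).
* [Kol13] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge (2013).
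* [KM98] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge (1998).
* [Law91] J. Lawrence, *Finite unions of closed subgroups of the $n$-dimensional torus*, DIMACS Ser. 4 (1991).
* [LL22] J. Liu, Y. Luo, *Second largest accumulation point of minimal log discrepancies of threefolds*, arXiv preprint (2022).
* [LX21] J. Liu, L. Xiao, *An optimal gap of minimal log discrepancies for threefold non-canonical singularities*, J. Pure Appl. Algebra 225 (2021).
* [NS22] Y. Nakamura, K. Shibata, *Shokurov's index conjecture for quotient singularities*, arXiv:2209.04845.
* [NS23] Y. Nakamura, K. Shibata, *Inversion of adjunction for quotient singularities III: semi-invariant case*, arXiv:2312.05808.
* [NS26] Y. Nakamura, K. Shibata, *A non-klt counterexample to Shokurov's index conjecture*, arXiv:2608.28038.
* [Pin74] H. Pinkham, *Deformations of algebraic varieties with $G_m$ action*, Astérisque 20 (1974).
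* [Rei80] M. Reid, *Canonical 3-folds*, Journées de Géométrie Algébrique d'Angers (1980).
* [Rei94] M. Reid, *Nonnormal del Pezzo surfaces*, Publ. RIMS 30 (1994).
* [Xu14] C. Xu, *Finiteness of algebraic fundamental groups*, Compos. Math. 150 (2014).
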